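\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\renewcommand\Im{\mathop{\rm Im}}
\renewcommand\Re{\mathop{\rm Re}}
\newcommand\id{\mathrm{id}}
\newcommand\eps{\varepsilon}
\newcommand\CC{\mathbb C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\begin{document}

\title{The resonant normal form determines the analytic class of an
area-preserving map at a third order resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a real analytic area-preserving map with a generic elliptic fixed
point at the resonance of order three is determined by its formal normal form,
up to an analytic canonical change of variables and the reversal of time.
Thus a generic formal class contains at most two analytic classes, and there
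are formal classes with exactly two. The same holds for analytic families
which unfold the resonance. The genericity assumption is that one Stokes
constant does not vanish.
\end{abstract}

\section{Introduction}

Near an elliptic fixed point an area-preserving map is reduced to its normal
form by a change of variables which is only formal. The normal form is
integrable while the map, as a rule, is not, and effects such as the splitting
of separatrices are invisible at every finite order. It is therefore natural to
expect that many different analytic maps share one normal form. In this paper
we show that at a generic resonance of order three the normal form loses no
information except for the direction of time.

Let $F$ be a real analytic area-preserving map of a neighbourhood of the origin
in $\mathbb R^2$ with $F(0)=0$. Two such maps are called {\em formally\/} or
{\em analytically conjugate\/} if they are related by a real canonical change
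of variables of the corresponding kind. We first recall how these two notions
compare.

\medskip

\textbf{1. Hyperbolic fixed point.} The two classifications coincide by a
theorem of Moser \cite{Moser}.

\textbf{2. Non-resonant elliptic fixed point.} In general even the Birkhoff
normal form itself diverges \cite{PM,Kr}. There are theorems in which a formal
conjugacy implies an analytic one, see \cite{Ru,LS} for the Hamiltonian
setting, but they concern systems which turn out to be integrable.

\textbf{3. Resonant fixed point.} For resonant holomorphic germs in one
variable a formal class typically contains an infinite-dimensional space of
analytic classes \cite{Ec,Vo}. Klime\v s and Stolovitch \cite{KS} obtained a
classification by functional invariants for reversible maps of $\CC^2$ which
have an analytic first integral. For area-preserving maps individual analytic
invariants are known. These are the Stokes constants which control the
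exponentially small splitting of separatrices \cite{GS,Mou} (see also \cite{Ga}
for flows). We do not know of an earlier analytic classification of
non-integrable area-preserving maps at an elliptic point.

\medskip

The formal classification at a generic resonant elliptic point is due to
Gelfreich and Gelfreikh \cite{GG}. We say that $F$ has a {\em non-degenerate
resonance of order three\/} if its multipliers are $e^{\pm2\pi i/3}$ and the
quadratic part of $F^3$ is not zero. After a linear canonical change $DF(0)$ is
a rotation $R$ by $\pm2\pi/3$. We use symplectic polar coordinates,
$x_1+ix_2=\sqrt{2I}e^{i\varphi}$. By a {\em family\/} we mean an
area-preserving map $F_\eps$ which is real analytic in $(x,\eps)$ and fixes the
origin. An individual map is a family independent of $\eps$.

\begin{theorem}[\cite{GG}]\label{Thm:GG}
If $F_0$ has a non-degenerate resonance of order three, then $F_\eps$ is
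formally conjugate to $R\circ\Phi^1_H$, where $\Phi^1_H$ is the time-one map of
a formal Hamiltonian
\begin{equation}\label{Eq:nf}
H=IA(I,\eps)+I^{3/2}B(I,\eps)\cos3\varphi,\qquad A(I,0)=O(I^2),\quad B(0,0)>0 .
\end{equation}
The series $A$ contains no powers $I^k$ with $k\equiv1\pmod3$, the series $B$
contains none with $k\equiv2\pmod3$, and both series are unique.
\end{theorem}

\begin{definition}
The {\em time reversal\/} of $F$ is $F^*=\varsigma\circ F^{-1}\circ\varsigma$,
where $\varsigma$ is a reflection of the plane.
\end{definition}

The analytic class of $F^*$ does not depend on $\varsigma$. Since (\ref{Eq:nf})
is even in $\varphi$, the maps $F$ and $F^*$ always have the same normal form.

In Section~\ref{Se:stokes} we define a Stokes constant $\Theta(F)\in\CC$. It is
the first harmonic of the jump of the adiabatic invariant along a complex
separatrix of the fixed point. Our main result is the following.

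\begin{theorem}\label{Thm:main}
Let $F$ have a non-degenerate resonance of order three and let $\Theta(F)\ne0$.
A real analytic area-preserving map $G$ has the same normal form as $F$ if and
only if it is analytically conjugate to $F$ or to $F^*$.
\end{theorem}

In particular, a $C^\infty$ canonical conjugacy between $F$ and $G$ implies the
same conclusion. If $F$ is reversible by an analytic area-reversing involution,
its formal and analytic classes coincide. The proof also shows that the
condition $\Theta\neq0$ depends only on the normal form.

The assumption is generic and the alternative cannot be removed. To state this,
fix $h=bI^{3/2}\cos3\varphi$ with $b>0$ and a polydisc around the origin of
$\CC^2$. Let $\mathcal B$ be the Banach space of bounded holomorphic functions
$\chi=O(|x|^5)$ on the polydisc which are real for real $x$. Let $W_\chi$ be
the canonical map with the generating function $x_1x_2'+\chi(x_1,x_2')$. By
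Theorem~\ref{Thm:GG}, every map with a non-degenerate resonance of order three
is analytically conjugate to a map $R\circ\Phi^{1/3}_h\circ W_\chi$ for a
suitable $b$ and polydisc.

\begin{theorem}\label{Thm:gen}
The maps $R\circ\Phi^{1/3}_h\circ W_\chi$ with $\Theta\ne0$ correspond to an
open and dense subset of $\mathcal B$. Some of them are not analytically
conjugate to their time reversal.
\end{theorem}

\subsection*{Analytic classification of families}

Theorem~\ref{Thm:main} is a special case of the next statement.

\begin{theorem}\label{Thm:fam}
Let $F_0$ have a non-degenerate resonance of order three and let
$\Theta(F_0)\ne0$. If two families $F_\eps$ and $G_\eps$ have the same normal
form, then a canonical change of variables, real analytic in $(x,\eps)$ in a
neighbourhood of $(0,0)$, conjugates $G_\eps$ to $F_\eps$ or to $F^*_\eps$.
\end{theorem}

So the two series $A$ and $B$ determine the whole bifurcation in a fixed
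neighbourhood of the origin, including its invariant curves and its split
separatrices. We do not treat the case $\Theta=0$ or the resonances of order
$n\ge4$.

\subsection*{Structure of the paper}

The complex level curves of $h$ are punctured tori. Every rational direction on
the torus gives a family of complex invariant cylinders of $F^3$. The energy of
these cylinders, as a function of their period, is determined by the normal
form. We recover the map from these functions by letting the direction tend to
a fixed rational direction.

Section~\ref{Se:flat} introduces coordinates and Section~\ref{Se:stokes}
defines $\Theta$. In Section~\ref{Se:cyl} we construct the cylinders, and in
Section~\ref{Se:trans} the transition map between two adjacent families of
them. In Sections~\ref{Se:long} and~\ref{Se:rec} we show that the normal form
determines this transition map up to a reflection. Theorem~\ref{Thm:fam}
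follows from Propositions~\ref{Pro:rec} and~\ref{Pro:conj}.
Theorem~\ref{Thm:gen} is proved in Section~\ref{Se:gen}.

Several tools are borrowed. Lemma~\ref{Le:int} is a form of Neishtadt's theorem
\cite{Ne}, proved with the interpolating vector fields of Gelfreich and Vieiro
\cite{GV}. Invariant curves with complex rotation numbers and their
quasianalytic properties were studied in \cite{CMS,FKT}. Our transition map is
an analogue of the \'Ecalle--Voronin horn map, and its factorisation is a
non-linear Birkhoff factorisation of the kind used in \cite{KoS}. The constant
$\Theta$ is modelled on those of \cite{GS,Mou}, but we use no results about
splitting. A function of one variable has been recovered from normal form data
in other settings \cite{CdV,He}; here the unknown is a general map.

\section{Flat coordinates\label{Se:flat}}

\subsection{Prepared families}

From now on $x\in\CC^2$ and $\eps\in\CC$. We write $\Omega=dx_1\wedge dx_2$ and
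define Hamiltonian vector fields by $\Omega(X_H,\cdot)=dH$. We give $x$ degree
$1$ and $\eps$ degree $3$. The symbol $O_j$ denotes a series without terms of
degree less than $j$, and $\|x\|=\max(|x|,|\eps|^{1/3})$. All our objects are
holomorphic in $\eps$, no map changes $\eps$, and we usually omit it.
Composition is denoted by juxtaposition. The letters $c$ and $C$ stand for
positive constants.

Every jet of a formal canonical map is the jet of an analytic one, as one sees
by truncating a generating function. By Theorem~\ref{Thm:GG} we can therefore
assume that $F$ and $G$ are {\em prepared}:
\begin{equation}\label{Eq:prep}
F,\,G=R\,\Phi^{1/3}_h+O_4,\qquad h=bI^{3/2}\cos3\varphi ,
\end{equation}
and that they are conjugate by a formal canonical map $\id+O_2$. We put $X=X_h$
and $P=F^3=\Phi^1_h+O_4$. Objects associated with $G$ carry a tilde.

\subsection{The cubic Hamiltonian}

Let $\zeta=e^{2\pi i/3}$, $\gamma=i\sqrt3$ and $\gamma_0=e^{i\pi/3}$. The
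numbers $\gamma,\gamma_0$ form a basis of the lattice
$\Lambda=\mathbb Z[\zeta]$. Let $\mathcal P=\Lambda+\gamma/2$.

\begin{lemma}\label{Le:k}
The equation $k'=X(k)$ has an elliptic solution with
$h(k)=e_0\in\mathbb R\setminus\{0\}$ and with simple poles at the points of
$\mathcal P$ such that
\[
k(\theta+\gamma)=k(\theta),\quad k(\theta+\gamma_0)=Rk(\theta),\quad
k(\bar\theta)=\overline{k(\theta)},\quad k(-\theta)=\varsigma k(\theta),
\]
where $\varsigma$ is a reflection which preserves $h$. Near $\theta=0$ we have
$k(\theta-\gamma/2)=\theta^{-1}k_*(\theta^3)$ with $k_*$ holomorphic and
$v=k_*(0)$ real. The function $k$ maps
$(\CC\setminus\mathcal P)/(\mathbb Z\gamma+3\mathbb Z\gamma_0)$ bijectively onto
the curve $h=e_0$.
\end{lemma}

\begin{proof}
A non-zero level of $h$ is a smooth cubic with three real points at infinity,
and the time form extends to a holomorphic form without zeros on its closure.
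So a solution is an elliptic function which uniformises the curve. Take a real
solution with a pole at $0$, and let $v$ be the residue. Since
$\dot I^2=9(b^2I^3-h^2)$, the function $I$ is a multiple of the Weierstrass
function with $g_2=0$, $g_3>0$. After a real scaling
$k(\theta)\mapsto ck(c\theta)$ the poles form $\Lambda$.

The rotation $R$ preserves the time form and permutes the points at infinity
cyclically. Hence $k(\theta+\lambda)=R^{n(\lambda)}k(\theta)$ for a surjective
homomorphism $n:\Lambda\to\mathbb Z/3$. The reflection with $\varsigma v=-v$
preserves $h$ because $h(v)=0$. The solutions $k(\theta)$,
$\zeta k(\zeta\theta)$ and $\varsigma k(-\theta)$ have equal energies and equal
residues at $0$, so they coincide. Thus $n(\zeta\lambda)=n(\lambda)$, which
gives $n(\gamma)=n(1+2\zeta)=0$ and $n(\gamma_0)=\pm1$. Replacing $k(\theta)$ by
$-k(-\theta)$ changes this sign. Finally we shift $\theta$ by $\gamma/2$.
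\end{proof}

We use this $\varsigma$ to define $F^*$. It preserves (\ref{Eq:nf}), so $F^*$ is
prepared and is conjugate to $F$ by a formal map $\id+O_2$.

The {\em flat coordinates\/} $(t,L)$ are defined by
\[
x=L^{-1}k(t/L),\qquad\text{so that}\qquad
X=\partial_t,\quad h=e_0L^{-3},\quad\Omega=dt\wedge dh .
\]
For a function $s(L)$ and a number $\lambda$ let
\[
\Gamma_s(t,L)=(t+s(L),L),\qquad T_\lambda(t,L)=(t+\lambda L,L),\qquad
\iota(t,L)=(-t,L).
\]
The flat coordinates define a covering of $\{h\ne0\}$. Its deck group is
generated by $T_\gamma$, $T_{3\gamma_0}$ and the linear map $J$ which preserves
$t+\gamma L/2$ and multiplies $L$ by $\zeta^{-1}$. The reflection $\varsigma$
lifts to $\iota$, and complex conjugation lifts to
$\mathsf c(t,L,\eps)=(\bar t,\bar L,\bar\eps)$.

\subsection{Charts}

Let $D\subset\CC\setminus\mathcal P$ be open and let $\Sigma$ be an open sector.
We say that a function is defined {\em over\/} $(D,\Sigma)$ if it is holomorphic
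for $t/L$ in any given compact subset of $D$, for $L$ in any given closed
subsector, and for $|\eps L^3|$ below any given bound, provided $|L|$ is large
enough. Estimates are understood to be uniform on each such set. By Cauchy's
inequalities a map of the form $\id+O(1)$ has the derivative $\id+O(1/L)$.
Such maps can therefore be composed and inverted.

By (\ref{Eq:prep}) the maps $P$ and $F$ have lifts, denoted by the same letters,
which commute with $T_\gamma$ and $T_{3\gamma_0}$ and satisfy
\begin{equation}\label{Eq:lifts}
P=\Gamma_1+O(L^{-2}),\qquad F=T_{\gamma_0}\Gamma_{1/3}+O(L^{-2}),\qquad
F^3=T_{3\gamma_0}P .
\end{equation}

\begin{definition}
A {\em chart\/} is a map $\Psi=\id+O(1)$ over $(D,\Sigma)$ such that
$\Psi\Gamma_1=P\Psi$.
\end{definition}

We also regard a chart as a map into $\CC^2$. By (\ref{Eq:lifts}), $O(|L|)$
iterates of $P$ follow the flow of $X$ with an error $O(1/L)$, as long as $t/L$
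stays away from $\mathcal P$. So the formula $\Psi=P^n\Psi\Gamma_{-n}$ extends a
chart along segments of direction $\pm1/L$ which do not meet $\mathcal P$.

\begin{lemma}\label{Le:uni}
Let a holomorphic map $\Xi$ commute with $\Gamma_1$ and satisfy
$\Xi\Gamma_a=\Gamma_b\Xi$, where $\Im a\ne0$. Suppose that for each $L$ it is
defined in a horizontal strip of height greater than $|\Im a(L)|$. Then
$\Xi(t,L)=(t+s(L),f(L))$ and $b\circ f=a$.
\end{lemma}

\begin{proof}
The second component has the periods $1$ and $a$ in $t$, so it does not depend
on $t$. The same argument then applies to the $t$-derivative of the first
component, and this derivative equals $1$ because $\Xi$ commutes with
$\Gamma_1$.
\end{proof}

\subsection{Energy of an invariant curve}

Let $\alpha=x_1\,dx_2$ and define $W$ by $P^*\alpha-\alpha=dW$, $W(0)=0$. The
{\em energy\/} of a path $\beta$ from $x$ to $P(x)$ is $W(x)-\int_\beta\alpha$.
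By Stokes' formula its variation in the class of such paths equals
$\int\Omega(\beta',\delta\beta)$.

An {\em invariant curve\/} is a holomorphic function with $x(t+1)=P(x(t))$. The
energy of its arc from $t$ to $t+1$ does not depend on $t$, and we call it the
energy of the curve. If $P=\Phi^1_H$ and $H(0)=0$, Cartan's formula shows that
the energy of a trajectory is the value of $H$. The map $F$ preserves the
energy. Indeed, if $F^*\alpha-\alpha=dW_F$ (here the star is the pull-back),
then $W\circ F-W=W_F\circ P-W_F$, since both sides have the same differential
and vanish at $0$.

Suppose that in a chart $\Psi$ the area form is $\rho(L)\,dt\wedge dL$, and let
$E(L)$ be the energy of $\Psi(\cdot,L)$. The formula for the variation gives
\begin{equation}\label{Eq:en}
E'=\rho=-3e_0L^{-4}(1+O(1/L)),\qquad
\text{energy of }\Psi\beta=\int_\beta E\,dt
\end{equation}
for paths $\beta$ from $(t,L)$ to $(t+1,L)$. To check the second formula, note
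that its two sides agree on horizontal segments and have the same variation.

\section{Interpolation and the Stokes constant\label{Se:stokes}}

The map $P$ is the time-one map of a unique formal Hamiltonian
$\hat H=h+O_5$ which vanishes at $x=0$ \cite[Sections 3 and 7]{GG}. Let $H_m$
be its Taylor polynomial of degree $m+1$, and let $X_m$ be the vector field of
$H_m$.

\begin{lemma}\label{Le:int}
There is $c_0>0$, depending only on $h$, such that the following holds for large
$m$ in the ball $\|x\|\le c_0/m$.
\begin{itemize}
\item[\rm(i)] $H_m-H_l=O(\|x\|^{l+2})$ for each fixed $l$. Moreover,
$H_m-H_l$ and $X_m-X_l$ are $O(e^{-l})$ uniformly in $l\le m$.
\item[\rm(ii)] $P-\Phi^1_{H_m}$ and $H_m\circ P-H_m$ are $O(e^{-m})$.
\item[\rm(iii)] If an invariant curve of energy $E$ lies in the ball for
$|t-t_0|\le5m$, then $x'=X_m(x)+O(e^{-m})$ and $H_m(x)=E+O(e^{-m})$ at $t=t_0$.
\end{itemize}
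\end{lemma}

\begin{proof}
Let $\Delta g=g\circ P-g$ and $Y_m=\sum_{l=1}^m(-1)^{l-1}l^{-1}\Delta^l\id$. The
operator $\Delta$ raises the degree, so $Y_m$ agrees with
$X_{\hat H}=\log(1+\Delta)\,\id$ up to degree $m$. For some $c$ depending only
on $h$ and for large $m$, the first $m$ iterates of $P$ are bounded by $1$ on
$\|x\|\le c/m$. Hence $|Y_m|\le2^{m+1}$ there, and the part of degree $j$ of
$X_{\hat H}$ is $O((2j\|x\|/c)^j)$. This gives (i) on a ball of radius $c'/m$.

On this ball the function $Y_m-X_m$ and the functions in (ii) are $O(2^m)$, and
they vanish to order $m$. By the Schwarz lemma they are $O(e^{-2m})$ on a
smaller ball of radius $2c_0/m$. So they are $O(e^{-m})$ together with their
first derivatives for $\|x\|\le c_0/m$.

For an invariant curve, $Y_m(x(t_0))$ is the derivative at $t_0$ of the
polynomial which interpolates $x$ at $t_0,\dots,t_0+m$. It differs from
$x'(t_0)$ by
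\[
\pm\frac{m!}{2\pi i}\oint_{|s|=4m}\frac{x(t_0+s)\,ds}{s^2(s-1)\cdots(s-m)}
=O(3^{-m}).
\]
This proves the first claim of (iii) on $[t_0,t_0+1]$. So the arc is
$O(e^{-m})$-close to a trajectory of $X_m$. The functions $W$ of $P$ and of
$\Phi^1_{H_m}$ are also $O(e^{-m})$-close, and the second claim follows.
\end{proof}

Let $u=t+\gamma L/2$ be the time measured from the pole $-\gamma/2$. By
Lemma~\ref{Le:k}, $x=u^{-1}k_*(hu^3/e_0)$. Thus $(u,h)$ are coordinates on a cone
$\mathcal V=\{|hu^3|<c_*\}$ around the line $\CC v$. On this cone $|x|$ is of
order $1/|u|$. For large $|u|$ and bounded $\eps u^3$ we have
\begin{equation}\label{Eq:u}
u\circ P=u+1+O(u^{-2}),\qquad X_mu=1+O(u^{-2}),\qquad H_m=h+O(u^{-5}),
\end{equation}
where the last two estimates hold in the ball of Lemma~\ref{Le:int}.

\begin{lemma}\label{Le:pass}
There are $c_1,C_1$, depending only on $h$, with the following property. Let $r$
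be large, $l=\lceil5\log r\rceil$, $|\eps|\le r^{-3}$, $x\in\mathcal V$ and
$|H_l(x)|\le c_1r^{-3}$. Suppose that the segment from $u(x)$ to $u(x)+n$,
$n\in\mathbb Z$, lies in the ring $C_1\log r\le|u|\le3r$. Then
$P^nx\in\mathcal V$ and
\[
u(P^nx)=u(x)+n+O(1/\log r),\qquad H_l(P^nx)=H_l(x)+O(r^{-4}).
\]
\end{lemma}

\begin{proof}
Choose $C_1$ so that Lemma~\ref{Le:int} applies to $H_l$ near the ring. While the
orbit stays in $\mathcal V$, the two estimates follow by summing (\ref{Eq:u})
and Lemma~\ref{Le:int}(ii). They imply $|hu^3|\le27c_1+o(1)$. If $c_1$ is small
this is less than $c_*/2$, and the next iterate is again in $\mathcal V$.
\end{proof}

Let $r$ be a large integer and $m=\lfloor c_2r\rfloor$. Here $c_2<1/40$ is so
small that Lemma~\ref{Le:int} applies for $|u|\ge r/4$, $|\eps|\le r^{-3}$. Let
$x_r(s,e)$ be the trajectory of $X_m$ which passes at the time $s=-r$ through
the point with $u=-r$ and $H_m=e$. For $|s+r|\le r/2$ and $|e|\le c_1r^{-3}/2$
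its coordinates are $u=s+O(1/r)$ and $h=e+O(r^{-5})$. Hence $(s,e)$ are
coordinates as well, and the derivatives of all these changes of variables are
bounded by powers of $r$. Put $s_r=-r+i\sqrt r$ and
\[
\Theta_r(e,\eps)=\int_{s_r}^{s_r+1}H_m\bigl(P^{2r}x_r(s,e)\bigr)\exp(-2\pi is)\,ds .
\]

\begin{proposition}\label{Pro:stokes}
The limit $\Theta=\lim_{r\to\infty}\Theta_r(0,0)$ exists. There is $C_2\ge4$,
depending only on $h$, such that $\Theta_r(e,\eps)=\Theta+o(1)$ for
$|e|,|\eps|\le r^{-C_2}$.

Let $x(s)\in\mathcal V$, $|s+r|\le r/2$, be an invariant curve with
$u(x(s))=s+O(1)$ and with energy $|E|\le r^{-4}$. Let $-r+\sigma$ be the
$s$-coordinate of $x(-r)$. Then
\begin{equation}\label{Eq:jump}
\int_{s_r}^{s_r+1}H_m\bigl(P^{2r}x(s)\bigr)e^{-2\pi is}\,ds
=e^{2\pi i\sigma}\Theta_r(E,\eps)+O(e^{-cr}).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{Le:pass} the function $g(s,e)=H_m(P^{2r}x_r(s,e))$ is holomorphic
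and bounded for $\Im s\ge C_1\log r+1$. Applying Lemma~\ref{Le:int}(ii) at both
ends of the orbit and using Cauchy's inequalities, we get
$g(s+1,e)=g(s,e)+O(e^{-cr})$ in a slightly smaller domain. So the segment of
integration can be moved within $\Im s\le2\sqrt r$ at the cost of $O(e^{-cr})$.
Moving it to the height $C_1\log r+2$ gives $\Theta_r=O(r^{2\pi C_1})$. By the
Schwarz lemma $\Theta_r(e,\eps)-\Theta_r(0,0)=o(1)$ for
$|e|,|\eps|\le r^{-C_2}$, where $C_2=2\pi C_1+4$.

By Lemma~\ref{Le:int}(iii) an invariant curve has the coordinates
$(s+\sigma,E)+O(e^{-cr})$ for $|s+r|\le r/4$. This gives (\ref{Eq:jump}). By
Lemma~\ref{Le:int}(i) the same is true for the curve $x_{r+1}(s,0)$, with $E=0$
and, in view of (\ref{Eq:u}), with $\sigma=O(r^{-2})$. Hence
\[
\Theta_{r+1}(0,0)=(1+O(r^{-2}))\,\Theta_r(0,0)+O(e^{-cr}),
\]
and the sequence converges.
\end{proof}

The number $\Theta$ depends only on $F_0$. This is the {\em Stokes constant\/}
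of the Introduction.

\section{Invariant cylinders\label{Se:cyl}}

Let $\lambda\ne0$ be a period of $k$, and let $\Pi_\lambda$ be a maximal open
strip parallel to $\lambda$ which contains no poles.

\begin{proposition}\label{Pro:cyl}
There is a chart over $\Pi_\lambda$ and the sector $\Im(\lambda L)>0$ which
commutes with $T_\lambda$.
\end{proposition}

\begin{proof}
Fix a point $\theta_0$ on the middle line of $\Pi_\lambda$ and a narrow closed
strip around this line. Let $\mathcal W$ be the Banach algebra of
$\lambda$-periodic functions whose Fourier series converge absolutely on this
strip. We look for a curve $x=L^{-1}K(t/L)$ with $K\in\mathcal W^2$, and we
solve for $K$ and a number $\nu$ the equations
\begin{equation}\label{Eq:K}
D_LK=f(K)+\nu K,\qquad\Omega(k(\theta_0),K(\theta_0))=0 .
\end{equation}
Here $D_LK(\theta)=L(K(\theta+1/L)-K(\theta))$ and
$f(K)=L^2(P(K/L)-K/L)=X(K)+O(1/L)$.

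On the harmonic $e^{2\pi ij\theta/\lambda}$, $j\ne0$, the operator
$D_L^{-1}-\partial_\theta^{-1}$ is the multiplication by $L^{-1}g(j/(\lambda L))$,
where
\[
g(\xi)=\frac1{e^{2\pi i\xi}-1}-\frac1{2\pi i\xi}
=O\Bigl(1+\frac1{\mathop{\rm dist}(\xi,\mathbb Z\setminus\{0\})}\Bigr).
\]
For an integer $l\ne0$ we have $|j/(\lambda L)-l|\ge\Im(\lambda L)/|\lambda L|$.
So on functions of zero mean
\[
\|D_L^{-1}-\partial_\theta^{-1}\|=O(1/\Im(\lambda L)).
\]
Split the first equation in (\ref{Eq:K}) into its mean and its part of zero
mean, and apply $D_L^{-1}$ to the latter. We get an $O(1/\Im(\lambda L))$
perturbation of the system obtained in the same way from $K'=X(K)+\nu K$.

The linearisation of this limit system at $(k,0)$ is a Fredholm operator of
index zero, because $\partial_\theta^{-1}$ is compact. An element $(\xi,\nu)$ of
its kernel satisfies $\xi'=DX(k)\xi+\nu k$. Then $(dh(k)\xi)'=3\nu e_0$, and
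periodicity gives $\nu=0$. The solutions of the homogeneous equation are spanned
by $k'$ and $k+\theta k'$, and the second one is not periodic. Since
$\Omega(k,k')=-3e_0\ne0$, the condition at $\theta_0$ gives $\xi=0$.

By the implicit function theorem (\ref{Eq:K}) has a unique solution near
$(k,0)$. It is holomorphic {\em in a whole half-plane\/} $\Im(\lambda L)>C$, it
satisfies $K=k+O(1/\Im(\lambda L))$, and its dependence on $f$ is Lipschitz.

It remains to see that $\nu=0$. Consider the quadratic form
$\mathcal A(K)=\int\Omega(K,K')\,d\theta$, where the integral is taken over a
period, and let $K_1=LP(K/L)$. Then $K(\theta+1/L)=K_1+\nu K/L$. The shift of
$\theta$ preserves $\mathcal A$ by Cauchy's theorem, and
$\mathcal A(K_1)=\mathcal A(K)$ because $P$ is canonical. Hence
\[
0=\mathcal A(K_1+\nu K/L)-\mathcal A(K_1)=\nu L^{-1}(2\mathcal A(k)+o(1)).
\]
As $\mathcal A(k)=-3\lambda e_0\neq0$, we get $\nu=0$. Thus $L^{-1}K(t/L)$ is a
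chart over the narrow strip, and it extends to $\Pi_\lambda$ by iteration.
\end{proof}

By Lemma~\ref{Le:uni} any other such chart, over any subsector, has the form
$\Psi\Gamma_s$ with $s=O(1)$. The density of $\Omega$ in the chart has the
periods $1$ and $\lambda L$, so it is independent of $t$ and (\ref{Eq:en})
applies. The energy $E_\lambda(L)$ does not depend on the choice of the chart.

\begin{proposition}\label{Pro:inv}
The energy is determined by the normal form: $E_\lambda=\tilde E_\lambda$.
\end{proposition}

\begin{proof}
Fix $\eta$ and put $\eps=\eta L^{-3}$. Then $E_\lambda$ is holomorphic in the
half-plane $\Im(\lambda L)>C$. For a large $m$ and a complex $\omega$ consider
the equation
\begin{equation}\label{Eq:ode}
K'=\omega^{-2}X_m(\omega K;\eta\omega^3)+\nu K
\end{equation}
with the same condition at $\theta_0$, on a narrower strip. By
Lemma~\ref{Le:int}(i) the argument above gives a periodic solution $K_{m,\omega}$
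which is holomorphic in a full disc $|\omega|\le c_3/m$. Here $\nu=0$, since
otherwise $H_m$ would not be periodic along the solution. Let $e_m(\omega)$ be
the value of $H_m$ on $\omega K_{m,\omega}$. This function is holomorphic in the
disc and bounded uniformly in $m$.

Take $m=\lfloor c|L|\rfloor$ with $c$ small. By Lemma~\ref{Le:int}(iii) the
solution of (\ref{Eq:K}) satisfies (\ref{Eq:ode}) with $\omega=1/L$ up to an
error $O(L^2e^{-m})$. So it differs from $K_{m,1/L}$ by the same amount, and
\[
E_\lambda(L)=e_m(1/L)+O(L^2e^{-m}).
\]

There is an analytic canonical map $\psi=\id+O_2$ with
$\tilde H_m\circ\psi=H_m+O_{m+2}$. It preserves periods and energies of closed
trajectories, so $e_m-\tilde e_m$ vanishes to order $m$ at $\omega=0$. If
$c\le c_3/3$, the Schwarz lemma gives $e_m(1/L)-\tilde e_m(1/L)=O(e^{-m})$. Thus
$E_\lambda-\tilde E_\lambda=O(e^{-c'|L|})$ uniformly in a half-plane. By the
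Phragm\'en--Lindel\"of principle (Watson's uniqueness theorem) such a function
vanishes identically.
\end{proof}

\section{The transition map\label{Se:trans}}

We now take $\lambda=\gamma$ and put
\begin{gather*}
\Pi=\{0<\Re\theta<\tfrac12\},\qquad\Pi_-=\Pi-\gamma_0,\qquad
\Sigma=\{|\arg L|<\tfrac{5\pi}{12}\},\\
\mathcal D=\{4|\Re\theta|+|\Im\theta|<\tfrac{\sqrt3}2\},\qquad
w=e^{2\pi it},\qquad q=e^{\pi i\gamma L}=e^{-\pi\sqrt3L}.
\end{gather*}
The strips $\Pi_-$ and $\Pi$ are separated by a row of poles. The rhombus
$\mathcal D$ contains the gap between the two adjacent poles $\pm\gamma/2$.

A {\em basic chart\/} is a chart $\Psi$ over $(\Pi,\Sigma)$ which commutes with
$T_\gamma$. The one constructed in Proposition~\ref{Pro:cyl} with
$\theta_0=1/4$ is called {\em standard}. By uniqueness it commutes with
$\mathsf c$. A basic chart defines the chart $\Psi_-=F^{-1}\Psi T_{\gamma_0}$
over $\Pi_-$. Both have the energy $E=E_\gamma$, and we write $\rho=E'$.

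Since $\tan\frac{5\pi}{12}<4$, both charts extend to $\mathcal D$ by iteration.
The {\em transition map\/}
\[
S=\Psi^{-1}\Psi_-=\id+O(1)
\]
commutes with $\Gamma_1$. So it extends to the strip
$|\Im t|\le\frac12(1-\delta)\Im(\gamma L)$ for every $\delta>0$. We call a map
{\em exact\/} if it commutes with $\Gamma_1$ and preserves $dt\wedge dE$ and the
integral of $E\,dt$ over a period. By (\ref{Eq:en}) the map $S$ is exact, and so
is every $\Gamma_s$.

\begin{lemma}\label{Le:fact}
There is a unique factorisation $S=U_+\Gamma_zU_-^{-1}$ such that $z(L)=O(1)$,
the maps $U_\pm$ are exact, and
\[
U_\pm=\id+O(|q|^{3/4}|w|^{\pm1})\quad\text{in every half-plane }\pm\Im t\ge-C .
\]
\end{lemma}

\begin{proof}
Write $S=\id+f$. In a fixed horizontal strip $Df=O(1/L)$, and the part of $f$
with zero mean in $t$ is $O(|q|^{3/4})$. Let $[\,\cdot\,]_-$ denote the sum of
the negative powers of $w$. The equation $g=-[f\circ(\id+g)]_-$ has a unique
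small solution by contraction in the algebra of absolutely convergent Fourier
series, and $g=O(|q|^{3/4})$. Put $U_-=\id+g$.

The function $SU_--\id$ contains no negative powers of $w$. Let $(z,\ell)$ be
its value at $w=0$. The integral of $E\,dt$ along $U_-(\cdot,L)$ equals $E(L)$,
as we see by letting $w\to\infty$. Along $SU_-(\cdot,L)$ it equals $E(L+\ell)$.
Since $S$ is exact, $\ell=0$. The pull-backs of $dt\wedge dE$ by $U_-$ and by
$SU_-$ coincide. Their density is holomorphic on the whole $w$-sphere, so it
equals its value $\rho(L)$ at infinity. Hence $U_-$ and $U_+=SU_-\Gamma_{-z}$
are exact. Conversely, any factorisation gives a small solution of the equation
for $g$.
\end{proof}

We expand the $L$-components of these maps:
\[
L\circ S=L+\sum_{l\in\mathbb Z}d_lw^l,\quad
L\circ U_+=L+\sum_{l\ge1}a_lw^l,\quad
L\circ U_-=L+\sum_{l\ge1}b_lw^{-l}.
\]
Up to terms quadratic in $U_\pm-\id$, which are $O(|q|^{3/2})$, we have
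\begin{equation}\label{Eq:abd}
d_0\approx0,\qquad d_l\approx e^{2\pi ilz}a_l,\qquad d_{-l}\approx-b_l\qquad(l\ge1).
\end{equation}

Replacing $\Psi$ by $\Psi\Gamma_s$ conjugates $S$ and $U_\pm$ by $\Gamma_s$. It
does not change $z$, it multiplies $a_1$ and $d_1$ by $e^{2\pi is}$, and it
multiplies $b_1$ by $e^{-2\pi is}$.

The time reversal $F^*$ has the basic chart $\iota\Psi_-\iota$, and the
corresponding chart over $\Pi_-$ is $\iota\Psi\iota$. Its transition map is
therefore
\begin{equation}\label{Eq:rev}
\iota S^{-1}\iota=(\iota U_-\iota)\,\Gamma_z\,(\iota U_+\iota)^{-1}.
\end{equation}

\begin{lemma}\label{Le:first}
Let $r$ be an integer of order $|L|^{1/C_2}$. Then
\begin{equation}\label{Eq:d1}
\rho\,d_1/q=e^{2\pi i\sigma}\Theta_r(E(L),\eps)+O(e^{-\sqrt r}),
\end{equation}
where $\sigma$ differs by $o(1)$ from a bounded continuous function of
$(L,\eps)$. Consequently
\begin{equation}\label{Eq:a1}
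a_1=(\Theta+o(1))\,qL^4e^{O(1)},\qquad b_1=(\bar\Theta+o(1))\,qL^4e^{O(1)},
\end{equation}
and the exponents $O(1)$ are continuous.
\end{lemma}

\begin{proof}
Let $n=\lfloor\delta|L|\rfloor$ with $\delta$ small, and write
$s=t+\gamma L/2$. We use Lemma~\ref{Le:pass} with $n$ in place of $r$.

Suppose that $|\Re s+n|\le2$ and $C\log|L|\le\Im s\le\delta^2|L|$. Then the point
$P^{2n}\Psi_-(t,L)$ has $u=s+2n+O(1)$ and $h=e_0L^{-3}+O(L^{-4})$. So its flat
coordinates are $(t+2n,L)+O(1)$, and the formula
$S=\Gamma_{-2n}\Psi^{-1}P^{2n}\Psi_-$ extends $S=\id+O(1)$ down to
$\Im s=C\log|L|$. Since $w=e^{2\pi is}/q$, this gives
$d_lq^{-l}=O(|L|^{2\pi Cl})$ for $l\geq1$. On the line $\Im s=\sqrt r$ the terms
with $l\le0$ are $O(e^{-c|L|})$. On this line we therefore have
\begin{equation}\label{Eq:ES}
E\circ S=E+\rho\,d_1q^{-1}e^{2\pi is}+O\bigl(|L|^{C'}e^{-4\pi\sqrt r}\bigr).
\end{equation}

By the same lemma the invariant curves
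\[
x_-(s,L)=P^n\Psi_-(t-n,L),\qquad x_+(s,L)=P^{-n}\Psi(t+n,L)
\]
are defined for $|s+r|\le r/2$ and $|s-r|\le r/2$ respectively. They have
$u=s+O(1)$ and energy $E(L)$. For $s\in[s_r,s_r+1]$ the definition of $S$ gives
$P^{2r}x_-(s,L)=x_+(s',L')$, where $s'=s+2r+O(1)$ and $L'=L\circ S(t,L)$. By
Lemma~\ref{Le:int}(iii) the value of $H_m$ at this point is
$E\circ S+O(e^{-cr})$. Now (\ref{Eq:d1}) follows from (\ref{Eq:ES}) and from
(\ref{Eq:jump}) applied to $x_-$. Up to $o(1)$, the number $\sigma$ is the
$t$-component of $\Psi_--\id$ at $s=-\delta|L|$.

For the standard chart $S$ commutes with $\mathsf c$, so
$d_{-1}(L,\eps)=\overline{d_1(\bar L,\bar\eps)}$. Then (\ref{Eq:a1}) follows from
(\ref{Eq:abd}). The form of (\ref{Eq:a1}) is not affected by a change of the
basic chart.
\end{proof}

\section{Long cylinders\label{Se:long}}

Let $\gamma_N=\gamma_0+N\gamma$. A line of direction $\gamma_N$ passes through
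the gap and then runs along $\Pi$ for about $N$ periods before it reaches the
next gap. We describe the corresponding cylinders by means of the map
\[
B_N=U_-^{-1}\,T_{-\gamma_N}\,U_+\Gamma_z .
\]
In this section $L$ ranges over a {\em fixed\/} domain $|\arg L|<\pi/6$,
$\Re L>L_0$, with $|\eps L^3|<2$, and $N$ tends to infinity. The domain may be
reduced slightly. Put $Q(L)=e^{2\pi i\gamma_NL}$, so that $|Q|\le e^{-cN|L|}$.

We use $y=\gamma_NL-z(L)$ as the second coordinate, and we write
$\Gamma_{-y}(t,y)=(t-y,y)$. The mean over a period in $t$ is denoted by
$\langle\cdot\rangle$. The first lemma holds for any triple $(U_+,z,U_-)$ with
the properties listed in Lemma~\ref{Le:fact}.

\begin{lemma}\label{Le:long}
For large $N$ there is a map $K=\id+O(|Q|^{1/3})$, holomorphic for
$|\Im t|\le\frac12\Im y+|L|$, which commutes with $\Gamma_1$ and satisfies
$B_NK=K\Gamma_{-y}$.
\end{lemma}

\begin{proof}
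For $|\Im t-\frac12\Im y|\le2|L|$ we have $B_N=\Gamma_{-y}+(f_1,f_2)$, where
$f=O(N|Q|^{1/2}e^{4\pi|L|})=O(|Q|^{1/3})$. We look for $K=(t+\xi,y+\eta)$ with
$\langle\xi\rangle=0$ and for a number $\nu(y)$ such that
\[
\xi(t-y)-\xi(t)=-\eta(t)+f_1\circ K,\qquad\eta(t-y)-\eta(t)=f_2\circ K-\nu .
\]
The means of these equations determine $\langle\eta\rangle$ and $\nu$. On the
other harmonics the left-hand sides are multiplications by $e^{-2\pi ily}-1$,
and these numbers exceed $\frac12$ in modulus. So we have a contraction in the
algebra of absolutely convergent Fourier series on the strip
$|\Im t-\frac12\Im y|\le|L|$. The equations show that the series for $\xi$ and
$\eta$ also converge, with a similar bound, on this strip shifted by $-y$. Hence
they converge between the two strips.

The curves $B_NK(\cdot,y)$ and $K(\cdot-y,y)$ differ by the translation
$(0,\nu)$. The integrals of $E\,dt$ along them are equal because $B_N$ is exact.
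The difference of these integrals is $\nu\,(dE/dy)(1+o(1))$, so $\nu=0$.
\end{proof}

Define
\begin{equation}\label{Eq:EN}
\mathcal E_N(y)=\int_{K(\cdot,y)}E\,dt=E(L)+O(|Q|^{1/3}),
\end{equation}
where the integral is taken over a period. The pull-back of $dt\wedge dE$ by $K$
has a doubly periodic density, so it equals $dt\wedge d\mathcal E_N$.

\begin{lemma}\label{Le:EN}
For any basic charts of $F$ and $G$ we have $z=\tilde z$, and
$\mathcal E_N=\tilde{\mathcal E}_N$ for all large $N$.
\end{lemma}

\begin{proof}
Fix $N$ and let $|L|$ be large depending on $N$. Proposition~\ref{Pro:cyl} with
$\lambda=3\gamma_N$ gives a chart $\Psi_N$ over the strip whose middle line is
$\mathbb R\gamma_N$. Let $F_N=T_{N\gamma}F$. Then $F_N^{-1}\Psi_NT_{\gamma_N}$ is
a chart of the same kind, so it equals $\Psi_N\Gamma_s$. The identity
$F_N^3=T_{3\gamma_N}P$ gives $s=-1/3$. Thus
\[
F_N^{-1}\Psi_N=\Psi_N\Gamma_{-\gamma_NL-1/3}.
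\]

Define $\Psi_{\rm mid}=\Psi_-U_-$ for $\Im t<1$ and
$\Psi_{\rm mid}=\Psi U_+\Gamma_z$ for $\Im t>-1$. These formulae agree by
Lemma~\ref{Le:fact}. They define a chart over a neighbourhood of the segment
$[-\frac34\gamma_N,\frac34\gamma_N]$, because the lower half of the segment lies
in $\Pi_-\cup\mathcal D$ and the upper half in $\Pi\cup\mathcal D$. The
definition of $\Psi_-$ gives $\Psi_{\rm mid}^{-1}F_N^{-1}\Psi_{\rm mid}=B_N$.

Hence $K^{-1}\Psi_{\rm mid}^{-1}\Psi_N$ conjugates $\Gamma_{-\gamma_NL-1/3}$ to
$\Gamma_{-y}$. It commutes with $\Gamma_1$ and is defined for
$|\Im t|\le\frac12(\Im(\gamma_NL)+|L|)$. By Lemma~\ref{Le:uni} it maps the line
$L={\rm const}$ to the line $y=\gamma_NL+1/3$. Since $U_-$ is exact,
(\ref{Eq:en}) gives
\[
\mathcal E_N(\gamma_NL+1/3)=E_{3\gamma_N}(L).
\]
By Proposition~\ref{Pro:inv} we get $\mathcal E_N=\tilde{\mathcal E}_N$ for large
$|L|$. By analytic continuation in $(y,\eps)$ this holds on the whole fixed
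domain.

Now fix $L$ and define $L'$ by $\gamma_NL-z(L)=\gamma_NL'-\tilde z(L')$. Since
$E=\tilde E$, formula (\ref{Eq:EN}) gives $L'-L=O(|Q|^{1/3})$. Therefore
$z(L)-\tilde z(L)=O(N|Q|^{1/3})$, and this tends to zero as $N\to\infty$.
\end{proof}

It is convenient to put $U=U_+$ and $V=\iota U_-\iota$. Both maps are
holomorphic at $w=0$, and their $L$-components have the coefficients $a_l$ and
$b_l$ respectively. By (\ref{Eq:rev}) {\em the time reversal exchanges $U$ and
$V$}.

Consider a map which preserves $dt\wedge dE$ and equals the identity at $w=0$.
Its lowest term in $w$ is the Hamiltonian vector field of a function $g(L)w^l$,
and the $L$-component of this field is $-2\pi il\,gw^l/\rho$. It follows that
$U\equiv\tilde U\pmod{w^j}$ if and only if $a_l=\tilde a_l$ for all $l<j$, and
similarly for $V$.

For $U=(t_U,L_U)$ and a holomorphic function $f(L)$ define
\[
\mathcal M_j(U,f)=\bigl\langle f(L_U)\,e^{-2\pi ijt_U}\bigr\rangle .
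\]
This is a function of $L$, and its value depends only on the $j$-jet of $f$ at
$L$.

\begin{lemma}\label{Le:var}
Let $j\ge1$ and $(U,V)\equiv(\tilde U,\tilde V)\pmod{w^j}$. Then for every $f$
\begin{equation}\label{Eq:mom}
\mathcal M_j\bigl(V,(\tilde a_j-a_j)f\bigr)
+\mathcal M_j\bigl(\tilde U,(\tilde b_j-b_j)f\bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
We compute the change of $\mathcal E_N$ near a fixed $L$ when first $U_+$ and
then $U_-$ is replaced by the corresponding map of $G$.

Conjugating $\tilde U_+U_+^{-1}$ by the scaling $w\mapsto\mu w$, $0\le\mu\le1$, we
obtain a path $\Xi_\mu$ of exact maps from $\id$ to $\tilde U_+U_+^{-1}$. It is
generated by a Hamiltonian
\[
\chi_\mu=j\mu^{j-1}g(L)w^j+O(w^{j+1}),\qquad g=-\frac{\rho\,(\tilde a_j-a_j)}{2\pi ij}.
\]
Let $K_\mu$ be the map of Lemma~\ref{Le:long} for the triple
$(\Xi_\mu U_+,z,U_-)$. It is analytic in $\mu$, and its equation reads
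\begin{equation}\label{Eq:Z}
Z:=\Xi_\mu U_+\Gamma_zK_\mu=T_{\gamma_N}U_-K_\mu\Gamma_{-y}.
\end{equation}
Write $\partial_\mu K_\mu=DK_\mu\,(\xi_t,\xi_y)$, and let $Y$ be the Hamiltonian
vector field of $\chi_\mu\circ Z$ with respect to $dt\wedge d\mathcal E_N$.
Differentiating (\ref{Eq:Z}) in $\mu$ and applying $DZ^{-1}$ we get
\[
Y+(\xi_t,\xi_y)=(\xi_t+\xi_y,\xi_y)\circ\Gamma_{-y}.
\]
The mean of the first component gives
$\langle\xi_y\rangle=\partial_y\langle\chi_\mu\circ Z\rangle/\mathcal E_N'$.
Consequently
\[
\partial_\mu\mathcal E_N=\mathcal E_N'\,\langle\xi_y\rangle
=\partial_y\langle\chi_\mu\circ T_{\gamma_N}U_-K_\mu\rangle .
\]

The last mean is taken at the height $\Im t=-\frac12\Im y$. By Cauchy's theorem
we can move it to the height $-\log N$. There $U_-$ changes $L$ by less than
$1/N$, so $w\circ T_{\gamma_N}U_-K_\mu=O(N^{2\pi}Q)$. If we drop the term
$O(w^{j+1})$ in $\chi_\mu$ and replace $K_\mu$ by the identity, the error is
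$O(N^C|Q|^{j+1/3})$. This bound holds on a unit disc in $y$, so it also holds
for the derivative. After integration in $\mu$ we see that $\mathcal E_N$ has
changed by
\[
\partial_y\mathcal M_j(V,gQ^j)+O(|Q|^{j+1/4}).
\]

The replacement of $U_-$ is treated in the same way, at the height $\log N$ and
with $\tilde U_+$ in the place of $U_+$. The Hamiltonian is now a multiple of
$w^{-j}$, which reverses the sign in the formula for $g$. The map $\Xi_\mu$
stands on the other side of (\ref{Eq:Z}), which reverses the sign once more.
The total change of $\mathcal E_N$ is zero by Lemma~\ref{Le:EN}. Hence
\[
\partial_L\Bigl[\mathcal M_j\bigl(V,(\tilde a_j-a_j)\rho Q^j\bigr)
+\mathcal M_j\bigl(\tilde U,(\tilde b_j-b_j)\rho Q^j\bigr)\Bigr]=O(N|Q|^{j+1/4}).
\]

The expression in the brackets equals $Q^jp(\gamma_N,L)$, where $p(\lambda,L)$ is
a polynomial in $\lambda$ which does not depend on $N$. So the polynomial
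$\partial_Lp+2\pi ij\lambda p$ tends to zero along the sequence
$\lambda=\gamma_N$, and it vanishes identically. Looking at the highest power of
$\lambda$ we get $p=0$. This is (\ref{Eq:mom}) for
$f=\rho\,e^{2\pi ij\lambda L}$, $\lambda\in\CC$. The $j$-jets of these functions
at a point span the space of all $j$-jets.
\end{proof}

\section{Reconstruction of the transition map\label{Se:rec}}

The next proposition is the main step of the proof.

\begin{proposition}\label{Pro:rec}
If $\Theta\ne0$, then $\tilde\Theta\ne0$. After replacing $F$ by $F^*$ if
necessary, there are basic charts such that $S=\tilde S$.
\end{proposition}

\begin{proof}
Evaluate (\ref{Eq:mom}) at a point $L_1$ with $f=(L-L_1)^j$. This gives
\begin{equation}\label{Eq:top}
b_1^j(\tilde a_j-a_j)+\tilde a_1^j(\tilde b_j-b_j)=0 .
\end{equation}
For $j=1$ the assumption of Lemma~\ref{Le:var} is empty, and we get
$\tilde a_1\tilde b_1=a_1b_1$. By (\ref{Eq:a1}) it follows that
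$\tilde\Theta\ne0$, and that the ratios of $a_1,b_1,\tilde a_1,\tilde b_1$ have
bounded holomorphic logarithms. So we can change both basic charts to achieve
\[
a_1=b_1=\tilde a_1=\tilde b_1\ne0 .
\]

Suppose that $(\tilde U,\tilde V)\ne(U,V)$, and let $j\ge2$ be the first order in
$w$ at which the pairs differ. By (\ref{Eq:top}),
\[
\tilde b_j-b_j=-(\tilde a_j-a_j)\not\equiv0 .
\]
Then (\ref{Eq:mom}) implies $\mathcal M_j(V,f)=\mathcal M_j(\tilde U,f)$ for all
$f$.

We claim that $\tilde U\equiv V\pmod{w^{j+1}}$. Otherwise let $l$, $2\le l\le j$,
be the first order at which these maps differ, and take $f=(L-L_1)^{j-l+1}$. At
$L=L_1$ the number $\mathcal M_j(V,f)$ is the coefficient of $w^{l-1}$ in
\[
(b_1+b_2w+\dots)^{j-l+1}\,e^{-2\pi ij(t_V-t)}.
\]
The second factors for $V$ and for $\tilde U$ agree modulo $w^l$. So
\[
\mathcal M_j(V,f)-\mathcal M_j(\tilde U,f)=(j-l+1)\,a_1^{j-l}(b_l-\tilde a_l),
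\]
which does not vanish identically. This contradiction proves the claim.

In particular $\tilde a_j=b_j$, and hence $\tilde b_j=a_j$ and
$a_j\not\equiv b_j$. Since $\tilde U\equiv U\pmod{w^j}$, we have shown that
\begin{equation}\label{Eq:alt}
U\equiv V\pmod{w^j},\qquad a_j\not\equiv b_j,\qquad
(\tilde U,\tilde V)\equiv(V,U)\pmod{w^{j+1}}.
\end{equation}

Now apply the same argument to $F^*$ and $G$. If the pairs $(V,U)$ and
$(\tilde U,\tilde V)$ were different, they would first differ at an order $j'>j$.
The first assertion of (\ref{Eq:alt}) would then give $V\equiv U\pmod{w^{j'}}$,
which contradicts $a_j\not\equiv b_j$.

Thus $(\tilde U,\tilde V)$ equals $(U,V)$ or $(V,U)$. Since $z=\tilde z$, the
map $\tilde S$ is the transition map of $F$ or of $F^*$. The identity extends
to the sector $\Sigma$ by analytic continuation.
\end{proof}

Applying the first assertion to $G=F^*$, we see that the Stokes constant of
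$F^*$ is not zero either.

\section{Construction of the conjugacy\label{Se:conj}}

\begin{proposition}\label{Pro:conj}
Let $F$ and $G$ be formally conjugate prepared families with $\Theta\ne0$ and
$S=\tilde S$. Then they are analytically conjugate.
\end{proposition}

\begin{proof}
{\em Step 1: gluing.} Put $\phi=\tilde\Psi\Psi^{-1}$ over $\Pi\cup\mathcal D$.
This map conjugates $P$ to $\tilde P$ and commutes with $T_\gamma$. It is
canonical because $E=\tilde E$. The equality $S=\tilde S$ means that over
$\mathcal D$ it coincides with $\tilde\Psi_-\Psi_-^{-1}=G^{-1}\phi F$.

The translates of $\Pi\cup\mathcal D$ by $\Lambda$ cover
$\CC\setminus\mathcal P$. Hence the rules $\phi T_\gamma=T_\gamma\phi$ and
$\phi F=G\phi$ extend $\phi$ to a map over $(\CC\setminus\mathcal P,\Sigma)$. In
view of (\ref{Eq:lifts}) it satisfies
\begin{equation}\label{Eq:phi}
\phi=\id+O(1),\quad\phi F=G\phi,\quad\phi T_\gamma=T_\gamma\phi,\quad
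\phi T_{3\gamma_0}=T_{3\gamma_0}\phi .
\end{equation}

Any other map $\phi_1$ with these properties, over a subsector of $\Sigma$,
equals $\phi P^l$ for an integer $l$. Indeed, $\Xi=\phi^{-1}\phi_1$ commutes with
$P$, $F$ and $T_\gamma$. So $\Xi\Psi=\Psi\Gamma_s$ by Lemma~\ref{Le:uni}, and then
$\Xi\Psi_-=\Psi_-\Gamma_s$. Thus $\Gamma_s$ commutes with $S$, and
$a_1e^{2\pi is}=a_1$. Since $a_1\ne0$, the function $s$ is an integer constant.

\medskip

{\em Step 2: descent.} The map $\mathsf c\phi\mathsf c$ satisfies
(\ref{Eq:phi}), so it equals $\phi P^l$. Conjugating by $\mathsf c$ once more
gives $P^{2l}=\id$. Hence $l=0$ and $\phi$ is real.

The map $J^{-1}\phi J$ satisfies (\ref{Eq:phi}) over the sector
$\frac\pi4<\arg L<\frac{5\pi}{12}$. So $J^{-1}\phi J=\phi P^l$ there or,
equivalently, $J\phi J^{-1}=\phi P^{-l}$ over the complex conjugate sector. On
the other hand, $\mathsf cJ\mathsf c$ equals $J^{-1}$ up to a translation by a
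period. Conjugating the first identity by $\mathsf c$ we therefore get
$J\phi J^{-1}=\phi P^{l}$. Again $l=0$.

Thus $\phi$ commutes with all deck transformations. As the opening of $\Sigma$
exceeds $2\pi/3$, it descends to a single-valued holomorphic map
$\phi(x)=x+O(|x|^2)$ on the part near the origin of the connected cone
\[
\mathcal C=\{\,|h(x)|>\delta|x|^3,\ |\eps|<|h(x)|\,\},
\]
where $\delta$ is small. This cone is invariant under
$(x,\eps)\mapsto(\omega x,\omega^3\eps)$, $\omega\in\CC\setminus\{0\}$. Expanding
in $\omega$ we get a convergent series $\phi=\sum_{j\ge1}\phi_j$, where $\phi_j$
is holomorphic on $\mathcal C$ and homogeneous of degree $j$.

\medskip

{\em Step 3: the functions $\phi_j$ are polynomials.} Fix a large $M$. We can
conjugate $G$ by an analytic canonical map which agrees with the formal
conjugacy to degree $M$, and change $\phi$ accordingly. This does not affect
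the claim that $\phi_1,\dots,\phi_j$ are polynomials. So assume that
$G=F+O_M$.

Let $\Psi$ and $\tilde\Psi$ now be the standard charts. Then
$\phi\Psi=\tilde\Psi\Gamma_s$ and $\phi\Psi_-=\tilde\Psi_-\Gamma_s$ with $s=O(1)$,
and $d_1=\tilde d_1e^{2\pi is}$. Take a large real $L_1$, let $|L/L_1-1|$ be
small, and put $r=\lfloor L_1^{1/C_2}\rfloor$ and $m=\lfloor c_2r\rfloor$. Call a
quantity {\em negligible\/} if it is $O(L_1^{C-M/C_2})$ with $C$ independent of
$M$.

The difference $\tilde\Psi_--\Psi_-$ is negligible by the Lipschitz dependence in
Proposition~\ref{Pro:cyl}. The orbits which define the curve $x_-$ in
Lemma~\ref{Le:first} have $O(L_1)$ steps and stay in the region $\|x\|=O(1/r)$.
In this region $\tilde P-P$ and $\tilde H_m-H_m$ are $O(r^{-M})$. By
Lemma~\ref{Le:pass} and Cauchy's inequalities, the derivatives of the iterates
along these orbits are bounded by a fixed power of $L_1$. Hence
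$\tilde\sigma-\sigma$ is negligible. By (\ref{Eq:d1}), $s$ differs by a
negligible amount from $s^\sharp(E(L),\eps)$, where
\[
s^\sharp(e,\eps)=\frac1{2\pi i}\log\frac{\Theta_r(e,\eps)}{\tilde\Theta_r(e,\eps)}
\]
with a suitable branch of the logarithm. By Proposition~\ref{Pro:stokes} this
function is holomorphic and bounded for $|e|,|\eps|\le1/L_1$. So the map
\[
\phi^\sharp(x)=\Phi_{H_m}^{\tau}(x),\qquad\tau=s^\sharp(H_m(x),\eps),
\]
is holomorphic and bounded on a {\em full\/} ball $\|x\|\le C'/L_1$, for any
given $C'$.

By Lemma~\ref{Le:int}(iii), up to negligible errors the curve $\Psi_-(\cdot,L)$
is a trajectory of $X_m$ on which $H_m=E(L)$. Thus $\phi-\phi^\sharp$ is
negligible for $t/L$ near $-1/4$ and small $\eps L^3$. After the rescaling
$(x,\eps)\mapsto(L_1x,L_1^3\eps)$ this set contains a fixed ball in $\mathcal C$,
and $\phi-\phi^\sharp$ is bounded on compact subsets of $\mathcal C$. The
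two-constants theorem gives $\phi-\phi^\sharp=O(L_1^{\nu(C-M/C_2)})$ on any given
compact subset, where $\nu>0$ does not depend on $M$. We take a compact set with
non-empty interior which is invariant under the scalings with $|\omega|=1$.
Averaging over these scalings, we get on this set
\[
\phi_j-\phi_j^\sharp=O\bigl(L_1^{\,j+\nu(C-M/C_2)}\bigr).
\]
The homogeneous parts $\phi^\sharp_j$ are polynomials of degree $j$. If $M$ is
large, the right-hand side tends to zero as $L_1\to\infty$. So $\phi_j$ is a
polynomial.

\medskip

{\em Step 4: convergence.} The polynomials $\phi_j$ are bounded by $C^j$ on a
ball in $\mathcal C$. By Bernstein's inequality for the growth of polynomials,
they are bounded by $(C')^j$ on the unit polydisc. So $\sum\phi_j$ converges in
a neighbourhood of $(0,0)$. By analytic continuation its sum is real, canonical
and conjugates $F$ to $G$.
\end{proof}

This completes the proof of Theorems~\ref{Thm:main} and~\ref{Thm:fam}.

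\section{Maps close to an integrable one\label{Se:gen}}

In this section we prove Theorem~\ref{Thm:gen}. The constructions of
Section~\ref{Se:stokes}, the standard chart and formula (\ref{Eq:d1}) do not use
the reality of the map. Their estimates are uniform on bounded subsets of the
complexification of $\mathcal B$. So $\Theta$ is a locally uniform limit of
holomorphic functions of $\chi$, and it is analytic on $\mathcal B$. For the
first assertion it is enough to check that $\Theta\not\equiv0$.

Let $\chi$ be a real homogeneous polynomial of degree five with $\chi(v)=1$ and
$\chi(Rv)=\chi(R^2v)=0$. Put $\mathcal N=R\,\Phi_h^{1/3}$ and
$F=\mathcal NW_{\mu\chi}$, and fix a large real $L$. At $\mu=0$ we have
$\Psi=\id$ and $\Psi_-=\Gamma_{-1/3}$. Moreover,
\[
h\circ P=h-\mu\,\partial_t\chi_1+O(\mu^2),\qquad
\chi_1=\chi+\chi\circ\mathcal N+\chi\circ\mathcal N^2 .
\]
The functions $E\circ\Psi^{-1}=h+\mu f_++O(\mu^2)$ and
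$E\circ\Psi_-^{-1}=h+\mu f_-+O(\mu^2)$ are invariant under $P$. So $f_\pm$ have
the period $\gamma L$ and satisfy $f_\pm(t+1)-f_\pm(t)=\partial_t\chi_1$. Let
$g_l$ be the Fourier coefficients of $f_+-f_-$ in the gap. Then
\[
\rho\,d_l=\mu\,g_le^{-2\pi il/3}+O(\mu^2).
\]

Choose real $t_\pm$ with $t_+/L\in\Pi$, $t_-/L\in\Pi_-$ and
$t_+-t_-\in\mathbb Z$. The difference equation gives
\[
g_l=\int_{t_+}^{t_++1}f_+w^{-l}dt-\int_{t_-}^{t_-+1}f_-w^{-l}dt
-\int_{t_-}^{t_+}\partial_t\chi_1\,w^{-l}dt .
\]
Shifting $t_\pm$ by $-\gamma L$ multiplies the right-hand side by $q^{2l}$. We
subtract the two expressions and use the difference equation again:
\[
(1-q^{2l})\,g_l=\oint\partial_t\chi_1\,w^{-l}dt=2\pi il\oint\chi_1\,w^{-l}dt .
\]
The contour is a parallelogram around the pole $-\gamma L/2$. It can be shrunk
to the circle $|u|=2$, on which $w^{-l}=q^le^{-2\pi ilu}$ and $\chi_1\to u^{-5}$
as $L\to\infty$. Computing the residue we get, for $l\ne0$,
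\begin{equation}\label{Eq:mel}
g_l=-\frac{(2\pi)^6}{24}\,|l|^5q^{|l|}\,(1+o(1)).
\end{equation}

If $\Theta$ vanished for all $\mu$, then by (\ref{Eq:d1}) the function
$\rho d_1/q$ would tend to zero as $L\to\infty$, uniformly in a complex disc in
$\mu$. So would its derivative at $\mu=0$, which contradicts (\ref{Eq:mel}).
Thus $\Theta\ne0$ for all small $\mu\ne0$.

Finally, suppose that for such a real $\mu$ an analytic canonical map $\psi$
conjugates $F$ to $F^*$. Its linear part commutes with $R$ and preserves $h$, so
it is a power of $R$. Composing $\psi$ with a power of $F$ we can assume that
$\psi=\id+O_2$. Take a basic chart $\Psi$ with $a_1=b_1$. Then $\psi\Psi$ and
$\iota\Psi_-\iota$ are basic charts of $F^*$ with the pairs $(U,V)$ and $(V,U)$.
They differ by a map $\Gamma_s$, and $s$ is an integer because $a_1=b_1\neq0$. So
$U=V$, and in particular $a_2=b_2$.

In terms of the standard chart this equality gives
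$a_2b_1^2=b_2a_1^2+O(\mu^4)$ for a fixed $L$. By (\ref{Eq:abd}) it means that
\[
d_2d_{-1}^2+d_{-2}d_1^2=O(\mu^4).
\]
But by (\ref{Eq:mel}) the left-hand side is a non-zero multiple of $\mu^3$ up to
$O(\mu^4)$, provided $L$ is large. So for small $\mu\ne0$ the maps $F$ and $F^*$
are not analytically conjugate. This proves Theorem~\ref{Thm:gen}.

\end{document}
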